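\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\let\ve=\varepsilon
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Surface tension of thin hard rods]{Surface tension and droplet shape for the isotropic-nematic transition of thin hard rods}
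\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the coexistence of the isotropic and nematic phases of freely rotating hard rods in three dimensions. We prove that the spatially inhomogeneous Onsager functional, with its excluded-volume kernel, $\Gamma$-converges to a positive multiple of the perimeter. For the hard-rod gas itself, in a box whose side grows at most like a small power of the aspect ratio, we obtain a large deviation principle of surface order. We also prove a Wulff theorem: slightly above the isotropic coexistence density, a uniformly random configuration of disjoint rods contains, on the macroscopic scale, a single spherical nematic droplet.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background of the interface problem for hard rods}

Onsager \cite{Ons} explained how a gas of long rods can order without any attraction. Take the rod length as the unit of length, and let $D\ll1$ be the diameter. For an integer $R\ge10$, put $\T_R=(\mathbb{R}/R\mathbb{Z})^3$ and $X_R=\T_R\times\Sp$. The sphere carries the uniform probability measure $\mathrm{d}\omega$. The rod $(x,\omega)\in X_R$ is the open $D/2$-neighbourhood of the segment $x+[-\frac12,\frac12]\omega$. The hard-rod gas of activity $z/D$ is the Poisson process on $X_R$ of intensity $(z/D)\ud x\ud\omega$, conditioned on the rods being disjoint. We denote its law by $\PP$. Given that there are $N$ rods, the law becomes the uniform measure $\PP_N$ on configurations of $N$ disjoint rods.

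Onsager's theory describes a homogeneous state by a density $f\ge0$ on $\Sp$, with grand potential
\begin{align*}
\cG_z(f)=\int_{\Sp}\psi(f)\ud\omega+\langle f,\cK f\rangle,\qquad
\psi(s)=s\log\frac sz-s,\qquad \cK f(\omega)=\int_{\Sp}|\omega\times\omega'|f(\omega')\ud\omega'.
\end{align*}
Here $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\Sp)$. We call $z$ a \emph{coexistence activity} if $\cG_z$ has both a constant minimizer $c_I$, the isotropic state, and a nonempty set $\cN$ of nonconstant minimizers, the nematic states. Such a $z$ exists (Lemma \ref{lem:wells}), and we fix one throughout.

For an inhomogeneous density $\rho\ge0$ on $X_R$, the excess grand potential is
\begin{align}\label{def:F}
\cF_R(\rho)={}&\int_{X_R}\psi(\rho)\ud x\ud\omega-R^3\min\cG_z\\ \nonumber
&+\int_{X_R}\int_{\Sp}\int_{[-\frac12,\frac12]^2}|\omega\times\omega'|\,\rho(x,\omega)\,\rho(x+t\omega-t'\omega',\omega')\ud t\ud t'\ud\omega'\ud x\ud\omega.
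\end{align}
The interface between the two phases has been computed from \eqref{def:F} by Doi-Kuzuu \cite{DK}, McMullen \cite{McM}, Chen-Noolandi \cite{CN}, Koch-Harlen \cite{KH} and Shundyak-van Roij \cite{SvR}. These works assume that $\rho$ depends on one space variable, and they use trial functions or numerics. They leave two questions open. Does \eqref{def:F} have a positive surface tension which governs arbitrary three-dimensional configurations? Does this tension describe the rods themselves?

For continuum theories of liquid crystals, the first question is well understood. Lin-Pan-Wang \cite{LPW} treated potentials with wells of positive dimension, and Lin-Wang \cite{LW} treated Ericksen's model. Lin-Wang-Zhang \cite{LWZ} found the tension and the anchoring of the Landau-de Gennes model with negative elastic anisotropy, by splitting the energy into nonnegative terms and a divergence. For nonlocal energies, Alberti-Bellettini \cite{AB} obtained the sharp-interface limit of scalar ferromagnetic models. Liu-Wang \cite{LiuW} and Taylor \cite{Tay} derived Oseen-Frank elasticity from molecular functionals with attractive kernels.

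On the microscopic side, droplet shapes are known for the Ising model \cite{DKS,Bod,CP}, and the van der Waals tension has been justified for Kac ferromagnets \cite{ABCP,BBBP}. For hard rods, nematic order has been proved on the square lattice \cite{DG,He}, and Onsager's functional has been derived within the range of the virial expansion \cite{JKT}. We know of no earlier rigorous result on the surface tension or the droplet shape of freely rotating rods. This paper answers both questions in the limit of thin rods.

\subsection{Presentation of the main results}

We locate the nematic phase with a local observable. Choose a Lipschitz map $\varphi:\Sp\to\mathbb{R}^p$ and a function $\vartheta\in C_b^2(\mathbb{R}^p;[0,1])$ such that $\Theta(\mu)=\vartheta(\int\varphi\ud\mu)$ satisfies
\[
\Theta(c_I)=0,\qquad\Theta=1\ \text{ on }\cN.
\]
Densities are identified with measures. By Lemma \ref{lem:wells}, one may take $\varphi=1$, so that $\Theta$ detects the higher density of the nematic phase. One may also take finitely many nonconstant spherical harmonics, so that $\Theta$ detects orientational order. All results hold for every such choice, and the constants $\sigma,\tau,m_0$ below do not depend on it.

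Divide $\T_R$ into unit cubes $\square$, and let $\T=(\mathbb{R}/\mathbb{Z})^3$. For a finite measure $\mu$ on $X_R$, define $u[\mu]:\T\to[0,1]$ by
\[
u[\mu](y)=\Theta\big(\mu(\square\times\cdot)\big)\quad\text{if }Ry\in\square.
\]
The first result is the sharp-interface limit of Onsager's functional.

\begin{theorem}\label{thm:1}
There is a constant $\sigma\in(0,\infty)$, given by \eqref{def:sigma} and \eqref{def:tau}, with the following properties. Put $I(u)=\sigma\Per(E)$ if $u=\chi_E$ with $E\subset\T$ of finite perimeter, and $I(u)=\infty$ otherwise. Let $R\to\infty$.
\begin{itemize}
\item If $\cF_R(\rho_R)\le CR^2$, then $\{u[\rho_R]\}$ is relatively compact in $L^1(\T)$.
\item If $u[\rho_R]\to u$ in $L^1(\T)$, then $\liminf R^{-2}\cF_R(\rho_R)\ge I(u)$.
\item If $I(u)<\infty$, there are $\rho_R$ with $u[\rho_R]\to u$ in $L^1(\T)$ and $R^{-2}\cF_R(\rho_R)\to I(u)$.
\end{itemize}
\end{theorem}

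For a configuration $\gamma$ of rods, let $|\gamma|$ be their number and let $\mu_\gamma=D\sum_{\xi\in\gamma}\delta_\xi$. We consider any sequence of systems with
\begin{align}\label{regime}
R\to\infty,\qquad D\le R^{-7}.
\end{align}

\begin{theorem}\label{thm:2}
Assume \eqref{regime}. Under $\PP$, the function $u[\mu_\gamma]$ satisfies the large deviation principle in $L^1(\T)$ with speed $R^2/D$ and rate function $I$. That is, for closed sets $\mathcal{C}$ and open sets $\mathcal{O}$,
\[
\limsup\frac{D}{R^2}\log\PP(u[\mu_\gamma]\in\mathcal{C})\le-\inf_{\mathcal{C}}I,\qquad
\liminf\frac{D}{R^2}\log\PP(u[\mu_\gamma]\in\mathcal{O})\ge-\inf_{\mathcal{O}}I.
\]
\end{theorem}

\begin{theorem}\label{thm:3}
There are $m_0,\tau>0$ and a finite set $\mathcal{D}\subset(0,\infty)$ with the following property. Assume \eqref{regime}, and let $DN/R^3\to c_I+m$ with $0<m<m_0$. Then
\[
\frac{D}{R^2}\log\PP(|\gamma|=N)\to-\tau m^{2/3}.
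\]
Moreover, let $\mathcal{B}_m$ be the family of round balls in $\T$ of volume $m/\Delta$ with $\Delta\in\mathcal{D}$. For each $\eta>0$ there is $c>0$ such that, for large $R$,
\[
\PP_N\Big(\min_{B\in\mathcal{B}_m}\|u[\mu_\gamma]-\chi_B\|_{L^1(\T)}\ge\eta\Big)\le e^{-cR^2/D}.
\]
\end{theorem}

\begin{remark}
For rods of length $L$, the tension in physical units is $\sigma k_BT/(LD)$. We assume nothing about the structure of $\cN$. If $\cN$ is a single orbit of the rotation group with density $c_N$, as computations indicate, then
\[
\mathcal{D}=\{c_N-c_I\},\qquad \tau=(36\pi)^{1/3}\sigma\,(c_N-c_I)^{-2/3}.
\]
Two further problems are not settled here. We do not take $R\to\infty$ at fixed $D$. We also do not decide whether $\sigma$ is attained by a one-dimensional profile with tangential director, whose numerical tension is about $0.156$ \cite{SvR}.
\end{remark}

Three features separate this problem from those in \cite{AB,LPW,LWZ}. First, the interaction is repulsive, so it does not favour slow variation of $\rho$. Second, the stiffness comes from entropy, and it controls each orientation $\omega$ only in the single direction $\omega$. Third, the director may vary on many scales at no cost of surface order, so competitors cannot be glued by a simple cut-off.

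Our starting point is the decomposition (Lemma \ref{lem:decomp})
\[
\cF_R(\rho)=\int_{\T_R}\Big\{(\cG_z-\min\cG_z)(\bar\rho)+\int_{\Sp}\big[\overline{\psi(\rho)}-\psi(\bar\rho)\big]\ud\omega\Big\}\ud x,
\]
where the bar denotes the average along the rod. As in \cite{LWZ}, two nonnegative terms remain after a term of integral zero is removed. The same use of Jensen's inequality occurs for the Lebowitz-Mazel-Presutti functional \cite{LMP,Pre}. Neither term controls the full spatial variation of $\rho$, but we show that their sum does (Proposition \ref{prop:coercive}). To pass to the gas, we show that the rescaled overlap kernel is close in operator norm to a piecewise constant kernel, and we interpolate between the two. This requires no smallness of the activity.

Section 2 treats the bulk energy and the decomposition. Theorem \ref{thm:1} is proved in Section 3, and Theorems \ref{thm:2} and \ref{thm:3} in Section 4. The estimate on the overlap kernel is in the Appendix.

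\section{Preliminary}
\subsection{Analysis on the bulk energy $\cG_z$}

The operator $\cK$ is compact and vanishes on odd functions. On spherical harmonics of degree $2l$ it has the eigenvalue
\[
-\frac{\pi}{4(2l-1)(l+1)}\binom{2l}{l}^2 16^{-l};
\]
see \cite{KR,Vol}. In particular, $\cK1=\pi/4$, and $-\pi/32\le\cK\le0$ on functions of mean zero. The value $-\pi/32$ is attained in degree two. Part (1) of the next lemma is the usual argument that a cubic term forces a first-order transition.

\begin{lemma}\label{lem:wells}
(1) A coexistence activity exists. At any such activity, $\cN$ is compact in $C(\Sp)$ and consists of Lipschitz functions with values in $[ze^{-2z},z]$.

(2) $\Delta_*:=\min_{f\in\cN}\int f\ud\omega-c_I>0$.

(3) $\cN$ is a finite disjoint union of compact, rotation-invariant sets $\cZ_1,\dots,\cZ_k$. Any two points of $\cZ_i$ are joined by a path in $\cZ_i$ which is Lipschitz in $C(\Sp)$.
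\end{lemma}

\begin{proof}
(1) Let $z>0$ be arbitrary for the moment. Replacing $f$ by $\min(f,z)$ does not increase $\cG_z$, so minimizers exist by the direct method. Since $\psi'(0+)=-\infty$, they solve
\begin{align}\label{EL}
f=ze^{-2\cK f}.
\end{align}
Hence $ze^{-2z}\le f\le z$, and $f$ has Lipschitz constant at most $2z^2$. Equation \eqref{EL} has one constant solution $c_I(z)$, which increases continuously from $0$ to $\infty$. The functional $\cG_z$ is strictly convex on $\{\sup f<16/\pi\}$. So if $c_I<16/\pi$, this set contains no other solution.

If $c_I\ge16/\pi$, the constant is not a minimizer. Indeed, with the Legendre polynomial $P_2=P_2(\omega_3)$,
\[
\cG_z\big(c_I(1+\ve P_2)\big)-\cG_z(c_I)=\frac{c_I}{10}\Big(1-\frac{\pi c_I}{16}\Big)\ve^2-\frac{c_I}{105}\ve^3+O(\ve^4).
\]
The set of $z$ for which $c_I(z)$ minimizes is therefore bounded. It is closed in $(0,\infty)$ and contains $(0,16/\pi)$. Let $z_c$ be its maximum. As $z\downarrow z_c$, a subsequence of nonconstant minimizers converges uniformly to a minimizer of $\cG_{z_c}$. Its supremum is at least $16/\pi>c_I(z_c)$, so $z_c$ is a coexistence activity. At any coexistence activity we have $\sup f\ge16/\pi>c_I$ on $\cN$, which gives compactness.

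(2) Let $f\in\cN$ and $c=\int f$. By \eqref{EL}, $\cK f$ is not constant, and so $\langle f,\cK f\rangle<\pi c^2/4$. Also by \eqref{EL}, $-\cG_z(f)=c+\langle f,\cK f\rangle$. Thus $c_I+\pi c_I^2/4<c+\pi c^2/4$.

(3) The map $f\mapsto f-ze^{-2\cK f}$ is real analytic on $C(\Sp)$, and its derivative is a compact perturbation of the identity. By the Lyapunov-Schmidt reduction, its zero set near $f_0\in\cN$ is the image of a finite-dimensional real analytic set under an analytic embedding. Such a set is locally connected, and any two points of a compact connected subanalytic set are joined in it by a rectifiable arc \cite[Theorem 6.10]{BM}. So every solution of \eqref{EL} near $f_0$ is joined to $f_0$ by a Lipschitz path of solutions. The functional $\cG_z$ is constant along this path, which therefore lies in $\cN$.

It follows that the classes of points joined by Lipschitz paths in $\cN$ are relatively open. By compactness there are finitely many, and each is compact. They are rotation invariant because $SO(3)$ is connected and the elements of $\cN$ are Lipschitz.
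\end{proof}

Put $\cZ_0=\{c_I\}$, $\cZ=\cZ_0\cup\cN$ and $W=\cG_z-\min\cG_z\ge0$. Define
\[
b=ez,\qquad a=ze^{-2b-1},\qquad\cA=\{f\in L^2(\Sp):a\le f\le b\}\supset\cZ.
\]
Distances in $\cA$ are measured in $L^2(\Sp)$.

\begin{lemma}\label{lem:W}
For $f,g\in\cA$ and $\eta>0$,
\begin{align}
W(g)&\le2W(f)+C\|f-g\|^2,\label{W1}\\
\|f-g\|^2&\le C\big(W(f)+W(g)+\|\cK(f-g)\|^2\big),\label{W2}\\
\dist(f,\cZ)&\le\eta+C_\eta W(f).\label{W3}
\end{align}
\end{lemma}

\begin{proof}
The function $W'(f)=\log(f/z)+2\cK f$ is uniformly bounded. For a small fixed $\ve$ we have $f-\ve W'(f)\ge a/2$, and Taylor's formula gives
\[
0\le W(f-\ve W'(f))\le W(f)-\tfrac\ve2\|W'(f)\|^2.
\]
So $\|W'(f)\|^2\le CW(f)$, and a second use of Taylor's formula proves \eqref{W1}.

For $h=f-g$, the bound $\psi''\ge1/b$ yields
\[
W(f)+W(g)\ge W(f)+W(g)-2W\Big(\frac{f+g}2\Big)\ge\frac1{4b}\|h\|^2+\frac12\langle h,\cK h\rangle,
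\]
which implies \eqref{W2}. Finally, let $W(f_n)\to0$ and $f_n\rightharpoonup g$ in $\cA$. Then $g\in\cZ$ by lower semicontinuity, and $f_n\to g$ strongly by \eqref{W2} and the compactness of $\cK$. Since $\cA$ is bounded, \eqref{W3} follows.
\end{proof}

\subsection{A decomposition of $\cF_R$}

Let $T\rho=\max(a,\min(\rho,b))$. Then
\begin{align}\label{trunc}
\cF_R(\rho)\ge\cF_R(T\rho)+\|\rho-T\rho\|_{L^1(X_R)}.
\end{align}
Indeed, cutting $\rho$ at $b$ lowers the interaction, and $\psi'\ge1$ on $[b,\infty)$. Raising the result to $a$ increases the interaction by at most $2b$ per unit of added mass, while $\psi'\le-2b-1$ on $(0,a]$. We may thus work with maps $x\mapsto\rho(x)=\rho(x,\cdot)\in\cA$. Define
\begin{align*}
\bar\rho(x,\omega)&=\int_{-1/2}^{1/2}\rho(x+t\omega,\omega)\ud t,\\
e(\rho)(x)&=W(\bar\rho(x))+\int_{\Sp}\big[\overline{\psi(\rho)}-\psi(\bar\rho)\big](x,\omega)\ud\omega.
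\end{align*}
The value $e(\rho)(x)$ depends only on $\rho$ in $B_{1/2}(x)$. The definition is covariant under translations and under simultaneous rotations of $x$ and $\omega$.

\begin{lemma}\label{lem:decomp}
For $\cA$-valued $\rho$ we have $\cF_R(\rho)=\int_{\T_R}e(\rho)\ud x$. For every $f\in\cA$,
\begin{align}\label{e:point}
0\le e(\rho)(x)\le2W(f)+C\int_{\Sp}\int_{-1/2}^{1/2}|\rho(x+t\omega,\omega)-f(\omega)|^2\ud t\ud\omega.
\end{align}
In particular $e(\rho)\le C$. If $w$ is $\cA$-valued and Lipschitz in $x$ on $U'=U+B_1$, then
\begin{align}\label{e:local}
\int_Ue(\rho)\ud x\le C\int_{U'}\big(W(w)+\|\nabla w\|^2+\|\rho-w\|^2\big)\ud x.
\end{align}
\end{lemma}

\begin{proof}
Taking the contact point $x+t\omega$ as the variable turns the interaction in \eqref{def:F} into $\int\langle\bar\rho,\cK\bar\rho\rangle\ud x$. The function $\psi(\rho)-\overline{\psi(\rho)}$ has integral zero. This proves the identity. Since $1/b\le\psi''\le1/a$,
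\begin{align}\label{jensen}
\frac1{2b}\big(\overline{\rho^2}-\bar\rho^2\big)\le\overline{\psi(\rho)}-\psi(\bar\rho)\le\frac1{2a}\big(\overline{\rho^2}-\bar\rho^2\big).
\end{align}
Together with \eqref{W1}, this gives \eqref{e:point}. For \eqref{e:local}, take $f=w(x)$, insert $w(x+t\omega,\omega)$, and integrate in $x$ with $t$ and $\omega$ fixed.
\end{proof}

We next compare $e$ with the nondegenerate density
\[
e_0(\rho)(x)=W(\rho(x))+\int_{|h|\le3}\|\rho(x+h)-\rho(x)\|^2\ud h.
\]
The splitting of the sphere in the following proof comes from the velocity averaging lemma \cite{GLPS}. We write $s(t)=(\sin t)/t$.

\begin{proposition}\label{prop:coercive}
For $\cA$-valued $\rho$ we have $\int_{\T_R}e_0(\rho)\ud x\le C\cF_R(\rho)$, with $C$ independent of $R$.
\end{proposition}

\begin{proof}
Let $\hat\rho(q,\omega)$ be the unitary Fourier transform in $x$, and put
\[
J=\sum_q\int_{\Sp}\min(1,|q\cdot\omega|^2)\,|\hat\rho|^2\ud\omega.
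\]
Averaging along the rod multiplies $\hat\rho$ by $s(q\cdot\omega/2)$. Hence \eqref{jensen} gives $J\le C\cF_R(\rho)$. Also $\int\|\rho-\bar\rho\|^2\le CJ$, so $\int W(\rho)\le C\cF_R(\rho)$ by \eqref{W1}.

Fix $|h|\le3$ and $0<\ve<1$, and set $v=\rho(\cdot+h)-\rho$. For $q\ne0$, the band $\{|q\cdot\omega|\le\ve|q|\}$ has measure $\ve$. Outside this band,
\[
|\hat v|\le3\min(1,|q|)\,|\hat\rho|\le3\ve^{-1}\min(1,|q\cdot\omega|)\,|\hat\rho|.
\]
Since $\|\cK\hat v(q)\|\le\int|\hat v(q,\omega)|\ud\omega$, the Cauchy-Schwarz inequality on the band and on its complement gives
\[
\int\|\cK v\|^2\ud x\le2\ve\int\|v\|^2\ud x+18\ve^{-2}J.
\]
By \eqref{W2}, $\int\|v\|^2\le C\cF_R(\rho)+C\int\|\cK v\|^2$. We choose $\ve$ small, absorb the term containing $v$, and integrate over $h$.
\end{proof}

\section{Asymptotics of Onsager's functional}

Let $Q_\ell=(-\ell/2,\ell/2)^3$. For $f,g\in\cZ$, let $[f,g]$ be the map equal to $f$ for $x_3<0$ and to $g$ for $x_3>0$. Define
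\begin{align}\label{def:sigma}
\sigma_{ij}=\inf\Big\{\frac1{\ell^2}\int_{Q_\ell}e(\rho)\ud x\Big\},
\end{align}
where the infimum is over $\ell\ge4$, $f\in\cZ_i$, $g\in\cZ_j$, and maps $\rho:\mathbb{R}^3\to\cA$ equal to $[f,g]$ outside $Q_{\ell-2}$. Rotation invariance gives $\sigma_{ij}=\sigma_{ji}<\infty$.

For a partition $\cE=(E_0,\dots,E_k)$ of $\T$ into sets of finite perimeter, put
\[
\Gamma_{ij}=\partial^*E_i\cap\partial^*E_j,\qquad\cP(\cE)=\sum_{i<j}\sigma_{ij}\cH^2(\Gamma_{ij}).
\]
We refer to \cite{AFP} for the standard facts about such partitions. For $\cA$-valued $\rho_R$, we write $\rho_R\to\cE$ if
\[
\sum_i\int_{E_i}\dist(\rho_R(Ry),\cZ_i)\ud y\to0.
\]

\subsection{Lower bound estimate}

\begin{proposition}\label{prop:compact}
Let $\rho_R$ be $\cA$-valued with $\cF_R(\rho_R)\le\Lambda R^2$. Along a subsequence, $\rho_R\to\cE$ for a partition with $\sum_i\Per(E_i)\le C\Lambda$, and $u[\rho_R]\to1-\chi_{E_0}$ in $L^1(\T)$.
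\end{proposition}

\begin{proof}
Let $f_\square\in\cA$ be the mean of $\rho_R$ over $\square$. If $\square$ and $\square'$ share a face, Jensen's inequality and \eqref{W1} give
\begin{align}\label{cubes}
W(f_\square)+\int_\square\|\rho_R-f_\square\|^2\ud x+\|f_\square-f_{\square'}\|^2\le C\int_\square e_0(\rho_R)\ud x.
\end{align}
Label each cube by the index of a set $\cZ_i$ nearest to $f_\square$. These sets are at positive distance from one another. By \eqref{W3} and \eqref{cubes}, neighbours with different labels satisfy $\int_{\square\cup\square'}e_0\ge c>0$. By Proposition \ref{prop:coercive}, the rescaled unions of cubes with equal labels have total perimeter at most $C\Lambda$. A subsequence converges in $L^1$ to a partition $\cE$. The other claims follow by summing \eqref{cubes} and \eqref{W3} over the cubes, since $\Theta$ is Lipschitz on $\cA$.
\end{proof}

\begin{proposition}\label{prop:lower}
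If $\rho_R\to\cE$, then $\liminf R^{-2}\cF_R(\rho_R)\ge\cP(\cE)$.
\end{proposition}

\begin{proof}
We use the blow-up method of Fonseca-M\"uller \cite{FM}. In Step 2 we average over the centre of a contraction, in the manner of Federer-Fleming \cite{FF}.

\emph{Step 1: blow-up.} We may assume that $R^{-2}\cF_R(\rho_R)$ has a finite limit. By Proposition \ref{prop:coercive}, we may also assume that the measures $R\,e(\rho_R)(Ry)\ud y$ and $R\,e_0(\rho_R)(Ry)\ud y$ converge weakly to finite measures $\lambda$ and $\lambda_0$ on $\T$. Let $\theta$ be the density of the absolutely continuous part of $\lambda$ with respect to $\cH^2|_{\Gamma_{ij}}$. It suffices to prove $\theta\ge\sigma_{ij}$ almost everywhere.

At $\cH^2$-almost every point of $\Gamma_{ij}$, the blow-ups of $E_i$ and $E_j$ are complementary half-spaces. The blow-ups of $\lambda$ and $\lambda_0$ at scale $r$, divided by $r^2$, converge to multiples of area on the separating plane. For $\lambda$ the multiple is $\theta$. Fix such a point, and let $r\to0$ with $R$ sufficiently large depending on $r$. After a rigid motion we obtain $\ell=rR\to\infty$ and maps $\rho=\rho_\ell:\mathbb{R}^3\to\cA$ with
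\begin{align}\label{blow1}
\int_{Q_\ell}e(\rho)\le(\theta+o(1))\ell^2.
\end{align}
Moreover, for each fixed $\delta\in(0,\frac14)$, the boxes $V^\pm=Q_{2\ell}\cap\{\pm x_3>\delta\ell\}$ satisfy
\begin{align}\label{blow2}
\int_{V^\pm}e_0(\rho)=o(\ell^2),\qquad\int_{V^\pm}\dist(\rho,\cZ^\pm)=o(\ell^3),
\end{align}
where $\cZ^-=\cZ_i$ and $\cZ^+=\cZ_j$.

\emph{Step 2: contraction to constant states.} Let $v$ be the convolution of $\rho$ in $x$ with a fixed mollifier supported in $B_1$. It is $\cA$-valued, and by \eqref{W1},
\[
P:=W(v)+\|\nabla v\|^2+\|v-\rho\|^2\le Ce_0(\rho).
\]
Take $\zeta(x)=\zeta_1(x/\ell)$, where $\zeta_1$ is smooth with values in $[0,1]$, vanishes on $Q_1$, and equals $1$ outside $Q_{1+\delta}$. Since $\zeta_1\ge0$ has bounded second derivatives, $\ell|\nabla\zeta|\le C_\delta\sqrt\zeta$. For $V=V^\pm$ and $x,y\in V$, put
\[
\Phi_y(x)=x+\zeta(x)(y-x)\in V.
\]
Then $|\nabla\Phi_y|\le C_\delta$, and we claim that
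\begin{align}\label{average}
\frac1{|V|}\int_V\int_VP(\Phi_y(x))\ud x\ud y\le C_\delta\int_VP.
\end{align}
Choose $\zeta_*=\zeta_*(\delta)>0$ so small that $x\mapsto\min(\zeta(x),\zeta_*)(y-x)$ is $\frac12$-Lipschitz on $V$ for all $y\in V$. On $\{\zeta<\zeta_*\}$, the map $\Phi_y$ is injective with Jacobian at least $1/8$, and we change variables in $x$. On $\{\zeta\ge\zeta_*\}$ we change variables in $y$, with Jacobian at least $\zeta_*^3$. This proves \eqref{average}.

By \eqref{blow2}, \eqref{average} and Chebyshev's inequality, there are $y^\pm\in V^\pm$ and $f^\pm\in\cZ^\pm$ such that $w^\pm=v\circ\Phi_{y^\pm}$ satisfies
\begin{align}\label{good}
\int_{V^\pm}\big(W(w^\pm)+\|\nabla w^\pm\|^2\big)=o(\ell^2),\qquad\|v(y^\pm)-f^\pm\|=o(1).
\end{align}
In $V^\pm$, the map $w^\pm$ equals $v$ inside $Q_\ell$ and equals $v(y^\pm)$ outside $Q_{(1+\delta)\ell}$.

\emph{Step 3: comparison.} Let $\ell'=(1+2\delta)\ell$ and $L=(1+3\delta)\ell$. Define
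\[
\tilde\rho=\begin{cases}\rho&\text{in }Q_\ell,\\
w^\pm&\text{in }V^\pm\cap(Q_{\ell'}\setminus Q_\ell),\\
[f^-,f^+]&\text{elsewhere}.\end{cases}
\]
For large $\ell$, this map is admissible in \eqref{def:sigma} for the cube $Q_L$. We estimate its energy in three regions.
\begin{itemize}
\item In $Q_{\ell-1}$ we have $e(\tilde\rho)=e(\rho)$.
\item In $(Q_L\setminus Q_{\ell-1})\cap\{|x_3|\le\delta\ell+1\}$, the density vanishes except within distance $1$ of $\partial Q_\ell$ or of the planes $x_3=0,\pm\delta\ell$. The contribution is at most $C(\delta\ell^2+\ell)$.
\item In $U=Q_{\ell'+1}\cap\{\pm x_3>\delta\ell+1\}$, we apply \eqref{e:local} with $w=w^\pm$. On $U'$, the quantity $\|\tilde\rho-w^\pm\|^2$ is at most $P$ in $Q_\ell$ and vanishes in $Q_{\ell'}\setminus Q_\ell$. It is $o(1)$ on the remaining layer, which has volume $O(\ell^2)$. By \eqref{blow2} and \eqref{good}, the contribution is $o(\ell^2)$.
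\end{itemize}
In the rest of $Q_L$ the density is zero. With \eqref{blow1} we obtain $(1+3\delta)^2\sigma_{ij}\le\theta+C\delta$. Now let $\delta\to0$.
\end{proof}

\subsection{Upper bound estimate}

\begin{proposition}\label{prop:upper}
Let $\cE$ be a polyhedral partition, and let $f_i\in\cZ_i$. There are $\cA$-valued $\rho_R$ such that $\rho_R(R\,\cdot)\to\sum_if_i\chi_{E_i}$ in $L^1(\T;L^2(\Sp))$ and $\limsup R^{-2}\cF_R(\rho_R)\le\cP(\cE)$.
\end{proposition}

\begin{proof}
Fix $\ve>0$. In the relative interior of each face $\Sigma$ of the interface, choose a compact polygon $\Sigma'$, so that the total omitted area is less than $\ve$. Choose smooth cut-offs $\zeta_\Sigma$ equal to $1$ near $\Sigma'$. We take their supports to be disjoint, to avoid the other faces, and to have total volume less than $\ve$.

If $\Sigma$ separates $E_i$ from $E_j$, choose a cell in \eqref{def:sigma} with value at most $\sigma_{ij}+\ve$, and rotate it to match $\Sigma$. Its end states still belong to $\cZ_i$ and $\cZ_j$. By Lemma \ref{lem:wells}, there are Lipschitz paths in these sets, parametrized by $[0,1]$, from $f_i$ and $f_j$ to the end states. On the two sides of $\Sigma$, compose these paths with $\zeta_\Sigma$. Outside the supports, use $f_i$ in $E_i$. This gives a map $w:\T\to\cZ$ which is Lipschitz in each phase and equals the end states near each $\Sigma'$.

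Start from $w(x/R)$. Place disjoint translates of the chosen cell along $R\Sigma'$, covering all but $C_\ve R$ of its area, and insert the cell configuration in each. Call the result $\rho_R$. For large $R$, the collar $Q_\ell\setminus Q_{\ell-2}$ ensures that each translate has exactly the energy of the cell. The remaining points within distance $1$ of the interface occupy a volume at most $C\ve R^2+C_\ve R$. At all other points $e(\rho_R)\le C_\ve R^{-2}$, by \eqref{e:point}. Thus
\[
\limsup R^{-2}\cF_R(\rho_R)\le\cP(\cE)+C_\cE\,\ve.
\]
A diagonal choice of $\ve\to0$ completes the proof.
\end{proof}

Apply Propositions \ref{prop:upper} and \ref{prop:compact} to a partition into two slabs with labels $i\ne j$. This gives $\sigma_{ij}>0$. Next take three slabs with labels $i,j,l$, and let the width of the slab $j$ tend to zero. Propositions \ref{prop:upper} and \ref{prop:lower}, with a diagonal argument, give
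\begin{align}\label{triangle}
\sigma_{il}\le\sigma_{ij}+\sigma_{jl}.
\end{align}
For $1\le i\le k$, put $\Delta_i=\max_{f\in\cZ_i}\int f\ud\omega-c_I$. Define
\begin{align}\label{def:tau}
\sigma=\min_{1\le i\le k}\sigma_{0i},\qquad\tau=(36\pi)^{1/3}\min_{1\le i\le k}\sigma_{0i}\Delta_i^{-2/3}.
\end{align}
Let $\mathcal{D}$ be the set of those $\Delta_i$ for which the second minimum is attained.

\begin{proof}[Proof of Theorem \ref{thm:1}]
If $\cF_R(\rho_R)\le CR^2$, then \eqref{trunc} shows that $u[\rho_R]-u[T\rho_R]\to0$ in $L^1$. Since $\cP(\cE)\ge\sigma\Per(E_0)$, the first two claims follow from Propositions \ref{prop:compact} and \ref{prop:lower}. For the third, approximate $E$ in volume and perimeter by polyhedral sets. Give these sets a label $i$ with $\sigma_{0i}=\sigma$, give their complements the label $0$, and apply Proposition \ref{prop:upper}.
\end{proof}

\subsection{Estimates with prescribed mass}

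By the theorem of Morgan-Johnson \cite{MJ}, there is $v_0\in(0,\frac12)$ such that every $E\subset\T$ with $0<|E|\le v_0$ satisfies $\Per(E)\ge(36\pi)^{1/3}|E|^{2/3}$, with equality only for round balls. Put $m_0=\Delta_*v_0$.

\begin{proposition}\label{prop:mass}
Let $0<m<m_0$ and $M_R/R^3\to c_I+m$.

(1) If $\int_{X_R}\rho_R=M_R$, then $\liminf R^{-2}\cF_R(\rho_R)\ge\tau m^{2/3}$. If equality holds, a subsequence of $u[\rho_R]$ converges in $L^1$ to $\chi_B$ with $B\in\mathcal{B}_m$.

(2) There are $\rho_R$ with $\int_{X_R}\rho_R=M_R$ and $R^{-2}\cF_R(\rho_R)\to\tau m^{2/3}$.
\end{proposition}

\begin{proof}
(1) We may assume that $R^{-2}\cF_R(\rho_R)$ has a finite limit. Truncation changes the mass by $O(R^2)$, so we may also assume that $\rho_R$ is $\cA$-valued and that $\rho_R\to\cE$. Then
\[
\Delta_*|\T\setminus E_0|\le m\le\sum_{i\ge1}\Delta_i|E_i|.
\]
In particular $|\T\setminus E_0|<v_0$. Put $\phi=\sum_{i\ge1}\sigma_{0i}\chi_{E_i}$. By \eqref{triangle}, the co-area formula and Minkowski's inequality,
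\begin{align*}
\cP(\cE)&\ge\int_0^\infty\Per\{\phi>t\}\ud t\ge(36\pi)^{1/3}\int_0^\infty|\{\phi>t\}|^{2/3}\ud t\\
&\ge(36\pi)^{1/3}\|\phi\|_{L^{3/2}}\ge\tau\Big(\sum_{i\ge1}\Delta_i|E_i|\Big)^{2/3}\ge\tau m^{2/3}.
\end{align*}
Proposition \ref{prop:lower} gives the bound. Suppose that equality holds throughout. The second inequality shows that $\T\setminus E_0$ is a ball, and the third that $\phi$ is constant on it. By the fourth, all nematic labels which occur attain the minimum defining $\tau$. They therefore share one value $\Delta\in\mathcal{D}$, and the last inequality shows that the ball has volume $m/\Delta$.

(2) Let $i$ attain the minimum defining $\tau$, and choose $f_i\in\cZ_i$ of mass $c_I+\Delta_i$. For small $\ve>0$, take a polyhedron $E$ which contains a ball of volume $m/\Delta_i$ and satisfies
\[
m<\Delta_i|E|<m+\ve,\qquad\sigma_{0i}\Per(E)\le\tau m^{2/3}+\ve.
\]
For large $R$, the map from Proposition \ref{prop:upper} has mass greater than $M_R$. Replace it by $c_I$ on a cube of side $tR$ at the centre of the ball. The mass is continuous in $t$, and it equals $M_R$ for some $t\le(2\ve/\Delta_i)^{1/3}$. Since $0\le e\le C$, the energy increases by at most $C\ve^{2/3}R^2+CR$. Let $\ve\to0$ diagonally.
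\end{proof}

\section{Asymptotics for the hard-rod gas}
\subsection{Comparison with Onsager's functional}

Append the constant function $1$ to the components of $\varphi$. We call a function $F$ of finite measures on $X_R$ \emph{$\Lambda$-admissible} if it is a $C^2$ function of the variables $\int_{\square\times\Sp}\varphi\ud\mu$, with each partial derivative of order one or two bounded by $\Lambda$.

\begin{proposition}\label{prop:micro}
For $\Lambda$-admissible $F$ and small $D$,
\[
\Big|D\log\EE\,e^{F(\mu_\gamma)/D}-\sup_{\rho\ge0}\big(F(\rho)-\cF_R(\rho)\big)\Big|\le CR^3D^{1/6}|\log D|,
\]
where $C$ depends only on $z$, $\varphi$ and $\Lambda$.
\end{proposition}

\begin{proof}
Let $k_D(\xi,\xi')$ be $1/D$ if the rods $\xi,\xi'$ overlap and $0$ otherwise. Let $n=\lceil D^{-1/6}\rceil$. Divide each $\square$ into $n^3$ equal cubes. Divide $\Sp$ into $6n^2$ pieces by projecting radially a square grid on the surface of a cube. The products form a partition of $X_R$ into $6n^5R^3$ cells $X^\alpha$, each of measure comparable to $n^{-5}$.

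Let $k_*$ be the average of $k_D$ over pairs of cells, and let $K_D,K_*$ be the integral operators with kernels $k_D,k_*$. Put $K_0\rho=2\overline{\cK\bar\rho}$. With $(\cdot,\cdot)$ the scalar product of $L^2(X_R)$,
\[
\mathcal{I}(\rho):=\int_{X_R}\psi(\rho)+\frac12(\rho,K_0\rho)=\cF_R(\rho)+R^3\min\cG_z.
\]
The Appendix proves the following bounds, in which the norms are operator norms on $L^2(X_R)$:
\begin{align}\label{kernel}
\|K_D-K_0\|+\|K_*-K_0\|\le\frac Cn,\qquad\int(k_D+k_*)(\xi,\xi')\ud\xi'\le C,\qquad0\le k_*\le Cn^3.
\end{align}
In particular $Dk_*\le Cn^{-3}\le\frac12$.

\emph{Step 1: interpolation.} Write $\mathrm{d}\gamma=\sum_N\frac{(z/D)^N}{N!}\ud\xi_1\cdots\mathrm{d}\xi_N$. For $0\le t\le1$, let $k^t=tk_D+(1-t)k_*$ and
\[
w_t(\gamma)=e^{F(\mu_\gamma)/D}\prod_{i<j}\big(1-Dk^t(\xi_i,\xi_j)\big),\qquad Z_t(F)=\int w_t(\gamma)\ud\gamma.
\]
Every factor in the product lies in $[0,1]$, and $\EE\,e^{F/D}=Z_1(F)/Z_1(0)$.

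Adding one rod changes $F/D$ by $O(1)$. The mixed second difference for two added rods is $O(D)$. So the function
\[
A_\gamma(\xi)=e^{[F(\mu_\gamma+D\delta_\xi)-F(\mu_\gamma)]/D}\prod_{\xi'\in\gamma}\big(1-Dk^t(\xi,\xi')\big)
\]
satisfies $0\le A_\gamma\le C$. Since $w_t(\gamma)\le e^{F(0)/D+C|\gamma|}$, we may differentiate $Z_t$ term by term. Singling out the differentiated pair gives
\[
\frac{\mathrm{d}Z_t}{\mathrm{d}t}=-\frac{z^2}{2D}\int w_t(\gamma)\iint(k_D-k_*)(\xi,\xi')A_\gamma(\xi)A_\gamma(\xi')\big(1+O(D)\big)\ud\xi\ud\xi'\ud\gamma.
\]
By \eqref{kernel}, the inner double integral is bounded in absolute value by $CR^3(n^{-1}+D)$. Hence
\begin{align}\label{step1}
D\,|\log Z_1(F)-\log Z_0(F)|\le CR^3/n.
\end{align}

\emph{Step 2: lower bound for $Z_0$.} The functional $F$ is Lipschitz in $L^1(X_R)$. As in \eqref{trunc}, the supremum of $F-\mathcal{I}$ may therefore be restricted to $0<\rho\le C$. For such $\rho$, apply Jensen's inequality with respect to the Poisson process of intensity $\rho/D$, whose expectation we denote by $\EE_\rho$. This yields
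\[
D\log Z_0(F)\ge\EE_\rho F(\mu_\gamma)-\int\psi(\rho)+\frac1{2D}\iint\log(1-Dk_*)\,\rho(\xi)\rho(\xi')\ud\xi\ud\xi'.
\]
Each variable of $F$ has variance $O(D)$, so $\EE_\rho F\ge F(\rho)-CR^3\sqrt D$. Using $\log(1-x)\ge-x(1+x)$ on $[0,\frac12]$ and \eqref{kernel}, we get
\begin{align}\label{step2}
D\log Z_0(F)\ge\sup(F-\mathcal{I})-CR^3/n.
\end{align}

\emph{Step 3: upper bound for $Z_0$.} Let $Z(\mathbf{N})$ be the contribution of configurations with $N_\alpha$ rods in $X^\alpha$ for each $\alpha$. Increasing $N_\alpha$ by one multiplies it by at most $C|X^\alpha|/(D(N_\alpha+1))$. This ratio is at most $\frac12$ once $N_\alpha\ge N_\alpha^*:=\lceil2C|X^\alpha|/D\rceil$, and $N_\alpha^*$ is comparable to $n$. Thus
\[
Z_0(F)\le\prod_\alpha(N^*_\alpha+2)\max_{\mathbf{N}\le\mathbf{N}^*}Z(\mathbf{N}),\qquad
D\sum_\alpha\log(N_\alpha^*+2)\le CR^3\frac{\log n}n.
\]
Fix $\mathbf{N}\le\mathbf{N}^*$, and let $\rho=DN_\alpha/|X^\alpha|$ on $X^\alpha$. Then $\rho\le C$. For every configuration counted in $Z(\mathbf{N})$,
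\[
F(\mu_\gamma)\le F(\rho)+\frac{CR^3}n,\qquad D^2\sum_{i<j}k_*(\xi_i,\xi_j)\ge\frac12(\rho,K_*\rho)-CDn^3R^3.
\]
Since $N!\ge(N/e)^N$, these configurations have $\mathrm{d}\gamma$-measure at most $\exp(-D^{-1}\int\psi(\rho))$. With $1-x\le e^{-x}$ and \eqref{kernel}, it follows that
\begin{align}\label{step3}
D\log Z_0(F)\le\sup(F-\mathcal{I})+CR^3n^{-1}\log n.
\end{align}
Apply \eqref{step1}--\eqref{step3} to $F$ and to $0$, and recall that $\min\cF_R=0$.
\end{proof}

\subsection{Large deviations of surface order}

From now on we assume \eqref{regime}. The error in Proposition \ref{prop:micro} is then $o(R^2)$, because $RD^{1/6}\le D^{1/42}$.

Let $\mathcal{U}=L^\infty(\T;[0,1])$ with the weak$^*$ topology. Fix a metric $d$ on the compact space $\mathcal{Y}=\mathcal{U}\times[0,\infty]$, and put $Y[\mu]=(u[\mu],R^{-3}\mu(X_R))$. For every $G\in C(\mathcal{Y})$,
\begin{align}\label{laplace}
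\frac D{R^2}\log\EE\,e^{R^2G(Y[\mu_\gamma])/D}-\sup_\rho\big(G(Y[\rho])-R^{-2}\cF_R(\rho)\big)\to0.
\end{align}
Indeed, suppose that $G(u,M)$ is a polynomial in $\arctan M$ and in finitely many integrals $\int u\phi$ with $\phi\in C(\T)$. Then $R^2G(Y[\cdot])$ is $C$-admissible, and Proposition \ref{prop:micro} applies. The general case follows from the Stone-Weierstrass theorem.

\begin{lemma}\label{lem:transfer}
(1) Let $\mathcal{C}\subset\mathcal{Y}$ be closed, and let $A_R$ be events on which $d(Y[\mu_\gamma],\mathcal{C})\to0$ uniformly. Suppose that $\limsup DR^{-2}\log\PP(A_R)=-\beta>-\infty$. Then, along a subsequence, there are $\rho_R$ such that $Y[\rho_R]$ converges to a point of $\mathcal{C}$ and $\limsup R^{-2}\cF_R(\rho_R)\le\beta$.

(2) Let $Y[\rho_R]\to Y_0$ and $\limsup R^{-2}\cF_R(\rho_R)\le\beta$. Then, for every neighbourhood $\mathcal{O}$ of $Y_0$, we have $\liminf DR^{-2}\log\PP(Y[\mu_\gamma]\in\mathcal{O})\ge-\beta$.
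\end{lemma}

\begin{proof}
For (1), take $G=-\Lambda d(\cdot,\mathcal{C})$ in \eqref{laplace}. Along a subsequence we find $\rho_R$ with
\[
\Lambda d(Y[\rho_R],\mathcal{C})+R^{-2}\cF_R(\rho_R)\le\beta+o(1).
\]
Let $\Lambda\to\infty$ diagonally and use compactness. For (2), take $G=-\Lambda d(\cdot,Y_0)$. The expectation in \eqref{laplace} is at least $e^{-(\beta+o(1))R^2/D}$. The complement of $\mathcal{O}$ contributes a negligible part of it when $\Lambda$ is large.
\end{proof}

We shall also use that, for a fixed set $E$, the map
\begin{align}\label{affine}
u\mapsto\|u-\chi_E\|_{L^1}=\int_E(1-u)+\int_{\T\setminus E}u
\end{align}
is weak$^*$ continuous on $\mathcal{U}$.

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\mathcal{C}\subset L^1$ be closed, and let $\mathcal{C}'$ be the weak$^*$ closure of $\mathcal{C}\cap\mathcal{U}$. Suppose that the upper limit in the theorem is $-\beta>-\infty$. Apply Lemma \ref{lem:transfer}(1) to $\mathcal{C}'\times[0,\infty]$. By Theorem \ref{thm:1}, there is $\chi_E\in\mathcal{C}'$ with $\sigma\Per(E)\le\beta$. By \eqref{affine}, $\chi_E\in\mathcal{C}$. This proves the upper bound.

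Again by \eqref{affine}, an $L^1$-neighbourhood of $\chi_E$ contains a weak$^*$ neighbourhood of $\chi_E$ in $\mathcal{U}$. The lower bound follows from Lemma \ref{lem:transfer}(2) and the last claim of Theorem \ref{thm:1}.
\end{proof}

\subsection{The droplet with a prescribed number of rods}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Write $p_N=\PP(|\gamma|=N)$ and $\beta_m=\tau m^{2/3}$.

\emph{Upper bounds.} Apply Lemma \ref{lem:transfer}(1) to $\mathcal{U}\times\{c_I+m\}$. Proposition \ref{prop:mass}(1) gives
\[
\limsup DR^{-2}\log p_N\le-\beta_m.
\]
Next let $\mathcal{C}_\eta$ be the set of $u\in\mathcal{U}$ such that $\|u-\chi_B\|_{L^1}\ge\eta$ for all $B\in\mathcal{B}_m$. It is weak$^*$ closed by \eqref{affine}. Apply the lemma to $\mathcal{C}_\eta\times\{c_I+m\}$. For the resulting sequence $\rho_R$, equality in Proposition \ref{prop:mass}(1) is impossible. Therefore
\begin{align}\label{strict}
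\limsup\frac D{R^2}\log\PP\big(|\gamma|=N,\ u[\mu_\gamma]\in\mathcal{C}_\eta\big)<-\beta_m.
\end{align}

\emph{Lower bound.} Fix $\ve>0$, put $M_R=DN+\ve R^2$, and choose $\Lambda>(\beta_m+1)/\ve$. The functional
\[
F(\mu)=-\Lambda\sqrt{1+(\mu(X_R)-M_R)^2}
\]
is $\Lambda$-admissible. Propositions \ref{prop:micro} and \ref{prop:mass}(2) give $\EE\,e^{F/D}\ge e^{-(\beta_m+o(1))R^2/D}$. Configurations with $\big|D|\gamma|-M_R\big|\ge\ve R^2$ contribute at most $e^{-\Lambda\ve R^2/D}$. Since $F\le0$, we conclude that
\[
\sum_{N\le N'\le N+2\ve R^2/D}p_{N'}\ge e^{-(\beta_m+o(1))R^2/D}.
\]
Dropping the constraints on one rod shows that, for $N'\ge N$ and large $R$,
\[
p_{N'+1}\le\frac{zR^3}{D(N'+1)}\,p_{N'}\le\frac z{c_I}\,p_{N'}.
\]
Hence $\liminf DR^{-2}\log p_N\ge-\beta_m-2\ve\log(z/c_I)$. Letting $\ve\to0$ proves the first claim. The second follows on dividing the probability in \eqref{strict} by $p_N$.
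\end{proof}

\section{Appendix}

We prove \eqref{kernel}. The rods $(x,\omega)$ and $(x',\omega')$ overlap exactly when $x-x'\in S+B_D$, where
\[
S=\{t\omega-t'\omega':|t|,|t'|\le\tfrac12\}.
\]
By Steiner's formula, $|S+B_D|=2D|\omega\times\omega'|+2\pi D^2+\frac43\pi D^3$. So $\int k_D\ud x'\le C$ for all $x,\omega,\omega'$. Averaging over cells gives the last two bounds in \eqref{kernel}.

Let $\omega\times\omega'\ne0$, and let $\nu$ be a unit normal to $S$. The prism $S+(-D,D)\nu$ fills $S+B_D$ up to a volume $O(D^2)$. At the spatial frequency $q$, the operators $K_0$ and $K_D$ therefore act on $L^2(\Sp)$ with the kernels
\[
\hat k_0=2|\omega\times\omega'|\,s(q\cdot\omega/2)\,s(q\cdot\omega'/2),\qquad\hat k_D=\hat k_0\,s(Dq\cdot\nu)+O(D),
\]
uniformly in $q,\omega,\omega'$. Since $|s(t)|+|s'(t)|\le C/(1+|t|)$,
\[
\int_{\Sp}(s^2+s'^2)(q\cdot\omega/2)\ud\omega\le\frac C{1+|q|}.
\]
As $|\omega\times\omega'|$ is Lipschitz, this implies
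\begin{align}\label{HS}
(1+|q|)\,\|\hat k_0\|_{L^2(\Sp\times\Sp)}+\|\nabla_\omega\hat k_0\|_{L^2(\Sp\times\Sp)}\le C.
\end{align}
From \eqref{HS} and $|1-s(Dq\cdot\nu)|\le D|q|$ we obtain $\|K_D-K_0\|\le CD$.

Estimate \eqref{HS} also shows that $K_0:L^2(X_R)\to H^1(X_R)$ is bounded uniformly in $R$. Let $\Pi$ be the projection onto functions constant on each cell. The cells are uniformly bi-Lipschitz images of five-dimensional cubes of side $1/n$, so Poincar\'e's inequality gives $\|(1-\Pi)K_0\|\le C/n$. Since $K_0$ is self-adjoint and $K_*=\Pi K_D\Pi$,
\[
\|K_*-K_0\|\le\|K_D-K_0\|+2\|(1-\Pi)K_0\|\le C/n.
\]

\end{document}
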